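\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\E}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\tH}{\widetilde{H}}

\newtheorem{thmi}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{On the homology of congruence subgroups of the classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, in every degree, the stable homology of the principal congruence subgroups of the linear, symplectic and orthogonal groups over a ring of algebraic integers. The coefficients are $\Z/q$, where $q$ is a power of a prime $p$ and $q$ divides the level. (For $p\leq 3$ we ask that $q^2$ divide the level, and for symplectic and orthogonal groups that $p$ be odd.) Up to a filtration, this homology is the tensor product of the exterior algebra on the Lie algebra with the completed homology, which is given by $K$-theory. For $SL_n(\Z)$ and coefficients in $\Fp$, this is a formula proposed by Calegari, which Randal-Williams had proved in a range of degrees bounded by $p$.

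We first reduce the formula to the existence of enough homology classes. We then construct these classes from unipotent subgroups, by a secondary operation attached to the $q$-th root of an elementary matrix.

For odd regular primes, this gives all the stable Betti numbers modulo $p$ of these subgroups of $SL_n(\Z)$.
\end{abstract}

\noindent{\small\emph{Keywords:} stable homology, congruence subgroups, classical groups, completed homology, algebraic $K$-theory.

\noindent\emph{Mathematics Subject Classification:} 20J06, 20H05, 11F75, 19D55.}

\section*{Introduction}

The homology of a principal congruence subgroup is a case of homology with twisted coefficients. By Shapiro's lemma, it is the homology of the ambient arithmetic group with coefficients in the regular representation of a finite classical group. Stable homology with \emph{polynomial} coefficients is well understood over finite fields, thanks to Betley \cite{Bet} and Suslin \cite{FFSS} for the linear groups and to Djament and Vespa \cite{DV} for the orthogonal and symplectic groups. The regular representation is not polynomial, and their theorems do not apply to it.

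The stable homology of $SL_n(\Z,N)=\ker(SL_n(\Z)\to SL_n(\Z/N))$ was computed rationally by Borel \cite{Bor}. Charney \cite{Cha} proved stability when $N$ is invertible in the coefficients. At the primes dividing $N$ the homology grows with $n$: Lee and Szczarba \cite{LS} showed that $H_1$ is $\mathfrak{sl}_n(\Z/N)$ for $n\geq3$. This growth is now known to be polynomial in each degree (see \cite{Put,CMNR,GL,Dja}), but these results do not determine the groups.

Calegari and Emerton \cite{CE} proved that the \emph{completed} cohomology $\tH^*$ of the tower $SL_n(\Z,p^\nu)$ does stabilise. Calegari \cite{Cal} related it to $K$-theory and computed the second homology at finite level. He proposed the formula
$$H^*(SL_n(\Z,p^\nu);\Fp)\simeq\Lambda^*(\mathfrak{sl}_n(\Fp)^\vee)\otimes\tH^*\qquad(n\text{ large}).$$
Randal-Williams \cite{RW} proved it for odd $p$, in a range of degrees bounded by $p$, by way of a computation of stable cohomology with polynomial coefficients. To our knowledge, for a given prime and level the formula was therefore known in only finitely many degrees.

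\medskip

We prove the formula in all degrees, and in greater generality. Let $R$ be the ring of integers of a number field. Let $G_n$ be one of $SL_n$, $Sp_{2n}$, $O_{n,n}$, and let $G$ be the colimit over $n$. Write $\E(R)\subset G(R)$ for the subgroup generated by the root elements. It is all of $G(R)$ in the first two cases \cite{BMS}. For a nonzero ideal $\fa$, put
$$\Gamma(\fa)=\ker(\E(R)\to\E(R/\fa)).$$
Fix a power $q>1$ of a prime $p$ and put $\kk=\Z/q$. Our hypothesis is the following.

\smallskip
\noindent(H) \emph{One has $\fa\subset qR$ if $p\geq5$, and $\fa\subset q^2R$ if $p\leq3$. If $G\neq SL$, then $p$ is odd.}
\smallskip

Let $\g_\Z$ be the colimit of the Lie algebras of the $G_n$. Put $\g=\g_\Z\otimes\fa/q\fa$, a free $\kk$-module. The \emph{completed homology} is
$$\tH_d=\varprojlim_m H_d(\Gamma(q^m\fa);\kk).$$
As far as $\fa$ is concerned, it depends only on the part of $\fa$ prime to $p$. Our main result is proved in paragraph~\ref{s-fund}.

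\begin{thmi}\label{t1}
Assume \emph{(H)}. For every $d$, the module $H_d(\Gamma(\fa);\kk)$ has a filtration by $\E(R)$-submodules with successive quotients
$$\Lambda^s\g\otimes\tH_{d-s}\qquad(0\leq s\leq d).$$
The bottom term $\tH_d$ is the submodule of invariants. It is isomorphic to $\varprojlim_m H_d(F_m;\kk)$, where $F_m$ is the homotopy fibre of $B\E(R)^+\to B\E(R/q^m\fa)^+$.
\end{thmi}

The homomorphism $\pi:\Gamma(\fa)\to\g$, $\gamma\mapsto\gamma-1$, induces a map $\pi_*$ from homology to $\Lambda^*\g$ (Definition~\ref{d-pi}). Theorem~\ref{t1} rests on the following statement.

\begin{thmi}\label{t2}
Assume \emph{(H)}. The map $\pi_*:H_*(\Gamma(\fa);\kk)\to\Lambda^*\g$ is surjective.
\end{thmi}

The proof of the two theorems has four steps.
\begin{enumerate}
\item The action of $\E(R)$ on homology becomes trivial deep in the tower. With a theorem of Lazard, this gives a spectral sequence $\Lambda^s\g\otimes\tH_t\Rightarrow H_{s+t}(\Gamma(\fa);\kk)$. For the linear groups, this step and the comparison with $K$-theory are due in substance to Calegari and Emerton \cite{CE,Cal}.
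\item Block sums reduce the collapse of this spectral sequence to Theorem~\ref{t2}.
\item The module $\Lambda^*\g$ is generated by monomials in the matrix units whose graphs are disjoint unions of paths and cycles. Paths are carried by unitriangular subgroups. Cycles have weight zero, so they are not.
\item We close a path into a cycle, using the fact that the missing edge is a $q$-th power in $\E(R)$. This is the new construction. For $p\geq5$, its obstruction vanishes because $\sum_{i<q}i$ and $\sum_{i<q}i^2$ are divisible by $q$.
\end{enumerate}

In finite rank we obtain Calegari's formula.

\begin{thmi}\label{t3}
Let $p$ be a prime and let $\nu\geq1$, with $\nu\geq2$ if $p\leq3$. Fix $d$. For $n$ large enough, there is an isomorphism of $\Lambda^*(\mathfrak{sl}_n(\Fp)^\vee)$-modules in degrees at most $d$:
$$H^*(SL_n(\Z,p^\nu);\Fp)\simeq\Lambda^*(\mathfrak{sl}_n(\Fp)^\vee)\otimes\tH^*.$$
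Here $\tH^*$ is the dual of $\tH_*$. If $p$ is odd and regular, the dimension of $H^d(SL_n(\Z,p^\nu);\Fp)$ is the coefficient of $t^d$ in
$$(1+t)^{n^2-1}\prod_{i\geq1}\frac{1+t^{2i(p-1)-1}}{(1-t^{2i(p-1)})(1-t^{4i-2})}.$$
\end{thmi}

We make no claim in the cases excluded by (H), such as $SL_n(\Z,3)$ at the prime $3$. We also do not determine the extensions in the filtration of Theorem~\ref{t1}.

\paragraph*{Organisation of the article}
Section~\ref{s1} defines $\pi_*$ and studies it for two kinds of auxiliary groups. Section~\ref{s2} constructs the spectral sequence, gives a criterion for its collapse, and makes the comparison with $K$-theory. Section~\ref{s3} contains the construction of homology classes and the proofs of Theorems~\ref{t1} and~\ref{t2}. Section~\ref{s4} proves Theorem~\ref{t3}. Two appendices recall facts on inverse systems and two classical computations of cohomology.

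\paragraph*{Notation used throughout}
Homology, tensor products, exterior powers and duals $(-)^\vee$ are taken over $\kk$ unless the context indicates otherwise. The matrix units are denoted by $E_{ij}$. For inverse systems, the word \emph{null} and the symbol $\approx$ are explained in Appendix~\ref{appA}.

\tableofcontents

\section{Formal framework}\label{s1}

\subsection{General hypotheses}

\begin{conv}
\textbf{Hypothesis (H) holds in the whole article.} We put $\fa_m=q^m\fa$, $\Gamma_m=\Gamma(\fa_m)$, $\Gamma=\Gamma_0$ and $Q_m=\Gamma/\Gamma_m$.
\end{conv}

The standard module has a basis $(e_i)_{i\geq1}$ in the linear case, and a hyperbolic basis $(e_i,f_i)_{i\geq1}$ otherwise. For a finite set $S$ of indices, let $\Gamma_m^S$ be the subgroup of $\Gamma_m$ acting only on the coordinates indexed by $S$. An element of $H_*(\Gamma_m)$ is \emph{supported in $S$} if it comes from $\Gamma_m^S$. We use the same words for $\Lambda^*\g$, and we write $\g_n$ for the part of $\g$ supported in $\{1,\dots,n\}$. Every element is supported in some finite set. Supports can be moved by the signed permutation matrices in $\E(\Z)$.

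Since $\fa^2\subset q\fa$, the map $\gamma\mapsto\gamma-1$ induces injective homomorphisms
\begin{equation}\label{e-layer}
\Gamma_m/\Gamma_{m+1}\to\g_\Z\otimes\fa_m/\fa_{m+1}.
\end{equation}
They are bijective, because the target is spanned by the $\E(\Z)$-conjugates of root vectors. The case $m=0$ defines $\pi:\Gamma\to\g$.

Let $x_1,\dots,x_s$ be linear forms on $\g$. The function
$$[\gamma_1|\cdots|\gamma_s]\mapsto x_1(\pi\gamma_1)\cdots x_s(\pi\gamma_s)$$
is a cocycle on the bar complex of $\Gamma$, which we denote by $x_1\otimes\cdots\otimes x_s$. Its class is alternating in the $x_i$. For odd $p$ this follows from the anticommutativity of the cup product. For $p=2$ we have $\fa^2\subset2q\fa$, so $x\circ\pi$ lifts to a homomorphism $\tilde x:\Gamma\to\Z/2q$. Then $x\otimes x$ is, up to sign, the coboundary of $\binom{\tilde x}{2}$.

\begin{defi}\label{d-pi}
The map $\pi_*:H_s(\Gamma)\to\Lambda^s\g$ is defined by
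$$(x_1\wedge\cdots\wedge x_s)(\pi_*y)=\langle x_1\otimes\cdots\otimes x_s,y\rangle.$$
The same formula defines $\pi_*$ for subgroups of $\Gamma$, and for $Q_m$ when $m\geq2$.
\end{defi}

This map is $\E(R)$-equivariant. For two commuting subgroups, it sends the Pontryagin product to the exterior product.

\begin{lm}\label{l-prod}
If $x,x'\in\Lambda^*\g$ have disjoint supports and lie in the image of $\pi_*$, then so does $x\wedge x'$.
\end{lm}

\begin{proof}
Choose lifts of $x$ and $x'$. Move the additional indices used by each lift, fixing the support of $x$ (respectively $x'$), so that the two lifts have disjoint supports. Then take their product.
\end{proof}

\subsection{Fundamental special cases}

\begin{lm}\label{l-unip}
Let $\prec$ be a strict partial order on a finite set. Let $T$ be the group of matrices $1+\sum_{i\prec j}a_{ij}E_{ij}$ with $a_{ij}\in\fa$. Then $\pi_*$ is an isomorphism
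$$H_*(T)\simeq\Lambda^*\Big(\bigoplus_{i\prec j}(\fa/q\fa)E_{ij}\Big).$$
\end{lm}

\begin{proof}
Order the pairs $i\prec j$ so that $(i,j)$ comes after $(i,l)$ and $(l,j)$ whenever $i\prec l\prec j$. A $\Z$-basis of $\fa$ then gives an ordered list of integer coordinates on $T$. The subgroups defined by the vanishing of the first $k$ coordinates form a central series with infinite cyclic quotients. Each coordinate, reduced modulo $q$, is a homomorphism on $T$, and it generates $H^1$ of the corresponding cyclic quotient. By induction and the Leray--Hirsch theorem, the square-free monomials in these classes form a basis of $H^*(T)$. Dualising gives the result.
\end{proof}

\begin{pr}\label{p-quot}
The map $\pi_*$ induces $H_s(Q_m)\approx\Lambda^s\g$. More generally, for an inverse system $(I_m)$ of $\kk$-modules with trivial action,
$$H_s(Q_m;I_m)\approx H_s(Q_m)\otimes I_m\approx\Lambda^s\g\otimes I_m.$$
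\end{pr}

\begin{proof}
Fix $n$. Let $K_m$ be the congruence subgroup of level $\fa_m$ in $G_n(R\otimes\Z_p)$, and put $K=K_0$. By \eqref{e-layer}, $Q_m$ is the colimit over $n$ of the groups $K/K_m$.

By Lazard's theorem (Theorem~\ref{t-laz}), the cup product map $\Lambda^s\g_n^\vee\otimes M\to H^s(K;M)$ is bijective for $M=\Fp$. It is then bijective for every finite $\kk$-module $M$, by induction on the length: surjectivity for a quotient of $M$ forces the connecting maps to vanish. The same holds for each $K_m$.

Thus $H^*(K_m)$ is generated by classes of degree one that vanish on $K_{m+1}$. So $H^t(K_m)\to H^t(K_{m+1})$ is zero for $t>0$. Dualise the Hochschild--Serre spectral sequences of the subgroups $K_m\subset K$ and apply (A2). The map $\Lambda^s\g_n\to H_s(K/K_m)$ has null kernel and cokernel, with a bound independent of $n$. This map is a section of $\pi_*$, so the first assertion follows by taking the colimit over $n$.

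Since $\Lambda^s\g$ is free, the systems $\mathrm{Tor}_i^\kk(H_s(Q_m),I_m)$ are null for $i>0$. The universal coefficient spectral sequence gives the second assertion.
\end{proof}

\section{Spectral sequence for the homology of a congruence tower}\label{s2}

\subsection{Action of the ambient group}

The following argument is the affine group argument used in the study of excision (compare \cite{SW}).

\begin{lm}\label{l-triv}
For each $t$ there is an integer $\delta$ such that, for all $m$, the image $I_{t,m}$ of $H_t(\Gamma_{m+\delta})\to H_t(\Gamma_m)$ is fixed by $\E(R)$.
\end{lm}

\begin{proof}
Let $y\in H_t(\Gamma_{m+\delta})$ be supported in $S$, and choose an index $j\notin S$. The root elements whose root involves $j$ generate $\E(R)$. Let $u$ be one of them. Enlarge $S$ so that $u$ is supported in $S\cup\{j\}$.

The element $u$ lies in the unipotent radical $U$ of a maximal parabolic subgroup on these indices, normalised by the classical group on $S$. In the linear case $U$ is the group of the $j$-th row or column. Otherwise it is the radical of the stabiliser of the line spanned by $e_j$ or $f_j$. Put $U_m=U(R)\cap\Gamma_m$.

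The group $U_m$ is a lattice, or a central extension of a lattice by a lattice. The inclusion $U_{m+1}\subset U_m$ is multiplication by $q$ on these lattices, so it is zero on their homology in positive degrees. Hence $(H_i(U_m))_m$ is null for $i>0$, with a bound depending only on $i$. By (A2), the kernels of the maps
$$H_t(U_m\rtimes\Gamma_m^S)\to H_t(\Gamma_m^S)$$
form a null system, with a bound $\delta$ depending only on $t$.

The inclusion of $\Gamma^S_m$ and its conjugate by $u$ are two sections of $U_m\rtimes\Gamma_m^S\to\Gamma_m^S$. So $u_*y-y$ comes from the above kernel at stage $m+\delta$, and it vanishes in $H_t(\Gamma_m)$.
\end{proof}

\subsection{Fundamental spectral sequence}

The extensions $\Gamma_m\to\Gamma\to Q_m$ give an inverse system of spectral sequences
$$E^2_{s,t}(m)=H_s(Q_m;H_t(\Gamma_m))\Rightarrow H_{s+t}(\Gamma).$$

\begin{pr}\label{p-ss}
There are $\E(R)$-equivariant isomorphisms
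$$E^2_{s,t}(m)\approx H_s(Q_m)\otimes I_{t,m}\approx\Lambda^s\g\otimes I_{t,m}.$$
\end{pr}

\begin{proof}
The system $H_t(\Gamma_m)/I_{t,m}$ is null, hence so is its homology over $Q_m$. We may therefore replace $H_t(\Gamma_m)$ by $I_{t,m}$. Now apply Lemma~\ref{l-triv} and Proposition~\ref{p-quot}.
\end{proof}

\subsection{Collapse and comparison with $K$-theory}

\begin{pr}\label{p-coll}
Suppose that $\pi_*:H_*(\Gamma)\to\Lambda^*\g$ is surjective. Then $H_d(\Gamma_m)\approx\tH_d$ for every $d$. The module $H_d(\Gamma)$ has an equivariant filtration with quotients $\Lambda^s\g\otimes\tH_{d-s}$, and its bottom term $\tH_d$ is the submodule of invariants.
\end{pr}

\begin{proof}
We first show that the image of
\begin{equation}\label{e-perm}
H_s(\Gamma)\otimes I_{t,m}\to E^2_{s,t}(m)
\end{equation}
consists of permanent cycles. Let $x\in H_s(\Gamma)$ be supported in $S$, and let $y\in I_{t,m}$. Since $y$ is invariant, it is supported in a set $S'$ disjoint from $S$. The block sum $\Gamma^S\times\Gamma_m^{S'}\to\Gamma$ maps the product extension
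$$\Gamma_m^{S'}\to\Gamma^S\times\Gamma_m^{S'}\to\Gamma^S$$
to the extension $\Gamma_m\to\Gamma\to Q_m$. Cross products are permanent cycles for the product extension, and one of them maps to $x\otimes y$. This proves the claim.

By the hypothesis and Proposition~\ref{p-ss}, the cokernel of \eqref{e-perm} is null. So all the differentials vanish modulo null systems. In the quotient category of Appendix~\ref{appA}, the constant system $H_d(\Gamma)$ therefore has a filtration
$$W_0\subset\cdots\subset W_d=H_d(\Gamma),\qquad W_s/W_{s-1}\approx\Lambda^s\g\otimes I_{d-s,m}.$$

Assume by induction that $(I_{t,m})_m$ is isomorphic to a constant system for $t<d$. Then so is $W_s/W_{s-1}$ for $s>0$. By (A1) and descending induction on $s$, so is every $W_s$. In particular this holds for $W_0\approx I_{d,m}\approx H_d(\Gamma_m)$. Taking inverse limits gives the filtration.

The action on $\tH_d$ is trivial by Lemma~\ref{l-triv}. For $s>0$, the module $\Lambda^s\g\otimes\tH_{d-s}$ has no nonzero invariant, because an invariant would be supported in two disjoint sets. This proves the last assertion.
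\end{proof}

\begin{pr}\label{p-K}
The maps $B\Gamma_m\to F_m$ induce $H_d(\Gamma_m)\approx H_d(F_m)$.
\end{pr}

\begin{proof}
Pull back the fibration $B\E(R)^+\to B\E(R/\fa_m)^+$ to $B\E(R/\fa_m)$. The natural map from $B\E(R)$ to the pullback is a homology isomorphism over $B\E(R/\fa_m)$. On fibres it is $B\Gamma_m\to F_m$. So, with $C_t(m)=H_t(F_m,B\Gamma_m)$, we have a spectral sequence
$$H_s(\E(R/\fa_m);C_t(m))\Rightarrow0.$$

Let $J$ be the augmentation ideal of $\kk[\E(R)]$. The group $\E(R/\fa_m)$ is perfect, so its plus construction is simply connected and $JH_t(F_m)=0$. The system $JH_t(\Gamma_m)$ is null by Lemma~\ref{l-triv}. Hence $J^2C_t$ is null.

If $C_t$ is null for $t<d$, the spectral sequence shows that $C_d/JC_d$ is null. Then $JC_d/J^2C_d$ is null as well, and so is $C_d$. The result follows by induction on $d$.
\end{proof}

\section{Case of the linear, orthogonal and symplectic groups}\label{s3}

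We now prove the surjectivity assumed in Proposition~\ref{p-coll}. The hyperbolic embedding maps the linear congruence subgroup into the symplectic and orthogonal ones, compatibly with $\pi$. We use it to view $\mathfrak{sl}\otimes\fa/q\fa$ as a submodule of $\g$ in all three cases.

\subsection{Paths and cycles}

\begin{defi}
A \emph{simple monomial} is an element
$$a_1E_{i_1j_1}\wedge\cdots\wedge a_sE_{i_sj_s}\qquad(a_r\in\fa)$$
in which the $i_r$ are distinct, the $j_r$ are distinct, and $i_r\neq j_r$ for every $r$. Its graph, with edges $i_r\to j_r$, is a disjoint union of oriented paths and of oriented cycles of length at least $2$.
\end{defi}

\begin{lm}\label{l-span}
The module $\Lambda^s\g$ is spanned by the $\E(\Z)$-translates of simple monomials.
\end{lm}

\begin{proof}
Since $p$ is nilpotent in $\kk$, we may work modulo $p$. The labels $a_r$ play no part in the argument, and we omit them.

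\emph{Linear case.} The module $\mathfrak{sl}(\Fp)$ is spanned by the elements $v\otimes\varphi$ with $\varphi(v)=0$. Consider a product $\bigwedge_r v_r\otimes\varphi_r$ of such elements. Choose $2s$ unused indices $\alpha_r,\beta_r$ and write
$$v_r=(v_r+e_{\alpha_r})-e_{\alpha_r},\qquad\varphi_r=(\varphi_r+e^*_{\beta_r})-e^*_{\beta_r}.$$
After expanding, we may assume that the $v_r$ are independent and that the $\varphi_r$ are independent.

By elementary linear algebra, such a family is determined up to $SL(\Fp)$ by the matrix $b_{rt}=\varphi_r(v_t)$, whose diagonal is zero. The map $SL(\Z)\to SL(\Fp)$ is surjective. Introducing a new index $(r,t)$ for each pair $r\neq t$, we may thus assume
$$v_t=e_{\alpha_t}+\sum_{r\neq t}e_{(r,t)},\qquad\varphi_r=e^*_{\beta_r}+\sum_{t\neq r}b_{rt}\,e^*_{(r,t)}.$$
Every term in the expansion of the product is now a multiple of a simple monomial.

\emph{Symplectic and orthogonal cases.} Here $p$ is odd, and the Lie algebra is $S^2V$ or $\Lambda^2V$, where $V$ is the standard module over $\Fp$. It is spanned by the products $v\cdot w$ with $v,w$ isotropic and orthogonal to each other. Any isometry can be multiplied by an isometry of an unused hyperbolic plane so as to lie in the image of $\E(\Z)$. We may therefore use all isometries.

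Consider a product $\bigwedge_r v_{2r-1}\cdot v_{2r}$ of such elements. As above, we may assume that the $2s$ vectors are independent. By Witt's theorem we may then assume
$$v_\alpha=e_\alpha+\sum_{\beta>\alpha}e_{(\alpha,\beta)}+\sum_{\beta<\alpha}b_{\beta\alpha}f_{(\beta,\alpha)},$$
where $(b_{\beta\alpha})$ is the Gram matrix. In each term of the expansion, every basis vector occurs at most once. No factor is $e_i\cdot f_i$, because $b_{2r-1,2r}=0$.

The factors are thus the edges of a graph without loops whose vertices have valence at most $2$. Orient its paths and cycles. Exchanging $e_i$ and $\pm f_i$ at suitable vertices, we can make the edge $i\to j$ equal to $\pm e_i\cdot f_j$. This is a multiple of the image of $E_{ij}$, so the term is a multiple of a simple monomial.
\end{proof}

\subsection{Closing a path}

\begin{conv}
\textbf{In this paragraph $G=SL$.} We fix $\ell\geq1$ and $a_0,\dots,a_\ell\in\fa$. We put
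$$b=a_0/q\in R,\qquad h=1+bE_{12},\qquad g=h^q\in\Gamma,\qquad N=1+h+\cdots+h^{q-1}.$$
The element $h$ acts by conjugation on $\Gamma$ and on $\g$. If $p\leq3$, then $b\in qR$, so $h$ acts trivially on $\g$.
\end{conv}

\begin{lm}\label{l-norm}
There is a class $z\in H_\ell(\Gamma)$ such that $Nz=0$ and
$$\pi_*z=a_1E_{i_0i_1}\wedge\cdots\wedge a_\ell E_{i_{\ell-1}i_\ell},$$
where $i_0=2$, $i_\ell=1$, and $i_k=k+4$ for $0<k<\ell$.
\end{lm}

\begin{proof}
Let $T$ be the group of Lemma~\ref{l-unip} for the order $0\prec1\prec\cdots\prec\ell$. Let $\zeta\in H_\ell(T)$ correspond to $a_1E_{01}\wedge\cdots\wedge a_\ell E_{\ell-1,\ell}$.

Let $u$ be an $R$-linear combination of $e_1,\dots,e_4$, and $\varphi$ one of $e_1^*,\dots,e_4^*$, with $\varphi(u)=0$. Put $w_0=u$, $\psi_\ell=\varphi$, and $w_k=e_{k+4}$, $\psi_k=e^*_{k+4}$ for $0<k<\ell$. Then $\psi_j(w_i)=\delta_{ij}$ whenever both are defined. So
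$$1+\sum_{i<j}a_{ij}E_{ij}\mapsto1+\sum_{i<j}a_{ij}\,w_i\otimes\psi_j$$
is a homomorphism $T\to\Gamma$. Let $z(u,\varphi)$ be the image of $\zeta$.

\emph{The class $z(u,\varphi)$ is additive in each variable, wherever it is defined.} Let $u',u''\in\ker\varphi$. Let $T'$ be the group of Lemma~\ref{l-unip} obtained by replacing $0$ with two incomparable elements $0',0''$. The vectors $u',u''$ define a homomorphism $T'\to\Gamma$ as above. There are three homomorphisms $i',i'',\Delta:T\to T'$, which copy the row $0$ into the row $0'$, into the row $0''$, and into both. Exactly one factor of $\pi_*\zeta$ lies in the row $0$. By Lemma~\ref{l-unip}, it follows that $\Delta_*\zeta=i'_*\zeta+i''_*\zeta$. Hence
$$z(u'+u'',\varphi)=z(u',\varphi)+z(u'',\varphi).$$
The argument for $\varphi$ is the same, with columns.

For $t\in R$, put
$$\Phi(t)=z(e_2+te_1,\;e_1^*-te_2^*),\qquad B(t)=z(te_1,te_2^*).$$
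The class $z=\Phi(0)$ has the required image under $\pi_*$, and $h^iz=\Phi(ib)$.

\emph{The function $\Phi+B-\Phi(0)$ is additive.} Let $t,t'\in R$, and put
\begin{gather*}
u=e_2+t(e_1+e_3)+t'(e_1+e_4),\\
\varphi_0=e_1^*-e_3^*-e_4^*,\qquad\varphi_3=e_3^*-te_2^*,\qquad\varphi_4=e_4^*-t'e_2^*.
\end{gather*}
Each of the three forms kills $u$. Their sum is $\varphi=e_1^*-(t+t')e_2^*$. Hence
$$\Phi(t+t')=z(u,\varphi_0)+z(u,\varphi_3)+z(u,\varphi_4)-z(te_3+t'e_4,\varphi).$$
Write $\equiv$ for equality modulo the sum of a function of $t$ and a function of $t'$. The three displayed summands of $u$ lie in $\ker\varphi_0$. The vectors $e_2+t(e_1+e_3)$ and $t'(e_1+e_4)$ lie in $\ker\varphi_3$, and symmetrically for $\varphi_4$. Additivity therefore gives
\begin{align*}
z(u,\varphi_0)&\equiv0,\\
z(u,\varphi_3)&\equiv-z(t'(e_1+e_4),te_2^*),\\
z(u,\varphi_4)&\equiv-z(t(e_1+e_3),t'e_2^*),\\
-z(te_3+t'e_4,\varphi)&\equiv z(te_3,t'e_2^*)+z(t'e_4,te_2^*).
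\end{align*}
Adding these relations, we find
$$\Phi(t+t')\equiv-z(t'e_1,te_2^*)-z(te_1,t'e_2^*)\equiv-B(t+t').$$
So $(\Phi+B)(t+t')$ is the sum of a function of $t$ and a function of $t'$. This means that $D=\Phi+B-\Phi(0)$ is additive.

We conclude that
$$Nz=\sum_{i=0}^{q-1}\Phi(ib)=q\,\Phi(0)+\frac{q(q-1)}{2}D(b)-\frac{q(q-1)(2q-1)}{6}B(b).$$
If $p\geq5$, the three coefficients vanish in $\kk$. If $p\leq3$, then $b\in qR$, so $D(b)=B(b)=0$.
\end{proof}

The next lemma is a chain-level computation of the second differential for a cyclic extension of $\Gamma$. Such differentials go back to Charlap and Vasquez \cite{CV}.

\begin{lm}\label{l-sec}
Let $s=\ell+1$, and let $z\in H_{s-1}(\Gamma)$ satisfy $Nz=0$. Let $\xi:\Lambda^s\g\to\kk$ be an $h$-invariant linear form that vanishes on the image of $\pi_*$. Then $\xi(\pi(g)\wedge\pi_*z)=0$.
\end{lm}

\begin{proof}
Represent $z$ by a cycle of the bar complex, again denoted by $z$. Choose a chain $w$ with $\partial w=Nz$. All these data lie in $\Gamma\cap SL_n(R)$ for some $n$, and we work in this group.

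Conjugation by $g$ is homotopic to the identity. Explicitly, $1-h^q=\partial\sigma+\sigma\partial$, where
$$\sigma[\gamma_1|\cdots|\gamma_r]=\sum_{i=0}^r(-1)^i[g\gamma_1g^{-1}|\cdots|g\gamma_ig^{-1}|g|\gamma_{i+1}|\cdots|\gamma_r].$$
Since $(h-1)N=h^q-1$, the chain
$$\kappa=\sigma z+(h-1)w$$
is a cycle.

Choose $c\in(\g_n^\vee)^{\otimes s}$ whose image in $\Lambda^s\g_n^\vee$ is the restriction of $\xi$. View $c$ as a cocycle. By hypothesis, $\langle c,\kappa\rangle=\xi(\pi_*\kappa)=0$. We have $\pi(g\gamma g^{-1})=\pi(\gamma)$, so expanding a determinant along one column gives
$$\langle c,\sigma z\rangle=\xi(\pi(g)\wedge\pi_*z).$$
It remains to prove that $\langle c,(h-1)w\rangle=0$.

If $p\leq3$, this holds because $h$ acts trivially on $\g$, hence fixes $c$.

Suppose $p\geq5$. Let $P^*$ be the complex of polynomial cochains of total degree $s$ on $\g_n$ (Proposition~\ref{p-add}). Evaluation through $\pi$ maps it $h$-equivariantly to the cochains of the group. Write $h^*$ and $N^*$ for the induced operators on cochains, and $\mathrm{d}$ for the differential.

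Since $H^s(P)=\Lambda^s\g_n^\vee$ and $\xi$ is invariant, we have $(h^*-1)c=\mathrm{d}\eta$ for some $\eta\in P^{s-1}$. As $h^q$ acts trivially on $\g_n$,
$$\mathrm{d}N^*\eta=((h^*)^q-1)c=0.$$
But $H^{s-1}(P)=0$, so $N^*\eta$ is a coboundary. Therefore
$$\langle c,(h-1)w\rangle=\langle\mathrm{d}\eta,w\rangle=\langle\eta,Nz\rangle=\langle N^*\eta,z\rangle=0.\qedhere$$
\end{proof}

\subsection{Fundamental theorem}\label{s-fund}

\begin{proof}[Proof of Theorem~\ref{t2}]
By Lemma~\ref{l-span} and the hyperbolic embedding, it is enough to treat $G=SL$. We argue by induction on $s$, the case $s=0$ being clear. Let $C$ be the cokernel of $\pi_*:H_s(\Gamma)\to\Lambda^s\g$.

A simple monomial with disconnected graph vanishes in $C$, by induction and Lemma~\ref{l-prod}. A simple monomial whose graph is a path vanishes in $C$, by Lemma~\ref{l-unip}. By Lemma~\ref{l-span}, $C$ is thus spanned by translates of cycles of length $s$. In particular we may assume $s\geq2$.

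\emph{The class of a cycle in $C$ depends only on its labels, and not on its indices.} Let $i$ be a vertex of the cycle and let $j$ be an unused index. The index $i$ occurs in exactly two factors, once as $e_i$ and once as $e_i^*$. Replace these by a vector $u$ and a covector $\varphi$ supported in $\{i,j\}$. This defines a linear map $u\otimes\varphi\mapsto\Theta(u\otimes\varphi)$ from the $2\times2$ integer matrices to $C$, equivariant for $SL_2(\Z)$. The elements $\Theta(E_{ij})$ and $\Theta(E_{ji})$ are paths, so they vanish. Hence $\Theta$ also vanishes on the matrix
$$(e_i+e_j)\otimes(e_i^*-e_j^*)=E_{ii}-E_{jj}-E_{ij}+E_{ji},$$
which is conjugate to $\pm E_{ij}$ under $SL_2(\Z)$. So $\Theta(E_{ii})=\Theta(E_{jj})$, which proves the claim.

Given an elementary matrix, we can therefore represent the class of a cycle on indices which that matrix does not involve. So $\E(R)$ acts trivially on $C$, and $C$ is spanned by cycles.

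Consider a cycle with labels $a_0,\dots,a_{s-1}$. Take $h$, $g$ and $z$ as in Lemma~\ref{l-norm}, with $\ell=s-1$. Then $\pi(g)=a_0E_{12}$, and $\pi(g)\wedge\pi_*z$ is a cycle with these labels. Every linear form $C\to\kk$ is invariant, so it kills this cycle by Lemma~\ref{l-sec}. Linear forms separate the elements of any $\Z/q$-module. Hence $C=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
Combine Theorem~\ref{t2} with Propositions~\ref{p-coll} and~\ref{p-K}.
\end{proof}

\begin{rem}
For $p=3$, $q=3$ and $\fa=3\Z$, the coefficient of $B(b)$ in Lemma~\ref{l-norm} is nonzero, and $\pi_*Nz\neq0$ when all the labels are nonzero in $\fa/3\fa$. The construction itself thus fails in this excluded case.
\end{rem}

\section{Some computations for congruence subgroups of $SL_n(\Z)$}\label{s4}

\begin{conv}
\textbf{In this section $G=SL$, $R=\Z$, $\kk=\Fp$ and $\fa=p^\nu\Z$,} with $\nu$ as in Theorem~\ref{t3}.
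\end{conv}

\subsection{Finite rank}

Put $\tH_t(n)=\varprojlim_m H_t(SL_n(\Z,p^m))$. We use the following result of \cite{CE}.

\begin{thm}[Calegari--Emerton]
For each $d$ there is an integer $n_0$ with the following property. For $t\leq d$ and $n\geq n_0$, the space $\tH_t(n)$ is finite-dimensional, $SL_n(\Z_p)$ acts trivially on it, and $\tH_t(n)\to\tH_t(n+1)$ is an isomorphism.
\end{thm}

\begin{proof}[Proof of the first assertion of Theorem~\ref{t3}]
In finite rank all the homology groups involved are finite-dimensional. We can therefore take the inverse limit of the spectral sequences of the tower. For $n\geq n_0$, the preceding theorem and Theorem~\ref{t-laz} give a spectral sequence converging to $H_*(SL_n(\Z,p^\nu))$, with
$$E^2_{s,t}=\Lambda^s\g_n\otimes\tH_t(n_0)\qquad(t\leq d).$$

By Theorem~\ref{t2}, there is an integer $n_1\geq2d+2$ such that, for all $s\leq d+1$, every element of $\Lambda^s\g_{2s}$ lifts to $H_s(SL_{n_1}(\Z,p^\nu))$. Let $n\geq n_0+n_1$. The block sum argument of Proposition~\ref{p-coll} shows that $\Lambda^s\g_{2s}\otimes\tH_t(n_0)$ consists of permanent cycles, for $s\leq d+1$ and $t\leq d$. These classes generate $E^2_{s,t}$ as an $SL_n(\Z)$-module, because $\Lambda^s\g_n$ is spanned by monomials involving at most $2s$ indices. So $E^\infty=E^2$ in total degrees at most $d$.

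Now dualise. The restriction $H^t(SL_n(\Z,p^\nu))\to\tH_t(n)^\vee$ is surjective for $t\leq d$. By multiplicativity, any linear section of it gives the required isomorphism of modules, with $\tH_t(n_0)^\vee$ in place of $\tH^t$.

Finally, take the colimit over $n$ of the filtrations just obtained. As in Proposition~\ref{p-coll}, it identifies $\tH_t(n_0)$ with the invariants in $H_t(\Gamma)$. These are $\tH_t$ by Theorem~\ref{t1}.
\end{proof}

\subsection{Regular primes}

\begin{proof}[Proof of the second assertion of Theorem~\ref{t3}]
It remains to read off $\tH^*$ from known results. Calegari \cite{Cal} (see also \cite{RW}) identified it with $H^*(Y;\Fp)$, where $Y$ is the homotopy fibre of $BSL(\Z)^+\to BSL(\Z_p)^+$, after $p$-completion. By \cite{HM}, the $p$-completed spectrum $K(\Z_p)$ is the connective cover of $TC(\Z)$.

For $p$ odd and regular, Rognes \cite{Rog} showed that the $p$-completed fibre of $K(\Z)\to TC(\Z)$ is $j\vee\Sigma^{-2}ko$, where $j$ is the connective image of $J$ spectrum. (The Lichtenbaum--Quillen conjecture, assumed there, is now a theorem of Voevodsky and Rost.) Hence $Y$ is $p$-adically equivalent to
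$$BGL(\mathbb{F}_l)^+\times SO/U,$$
where $l$ is a prime generating $(\Z/p^2)^\times$.

By Quillen \cite{Qui}, the cohomology of the first factor is the tensor product of a polynomial algebra on classes of degrees $2i(p-1)$ and an exterior algebra on classes of degrees $2i(p-1)-1$, for $i\geq1$. The cohomology of $SO/U$ is polynomial on classes of degrees $4i-2$, for $i\geq1$. Since $\dim\mathfrak{sl}_n=n^2-1$, the formula follows.
\end{proof}

\appendix

\section{Inverse systems}\label{appA}

An inverse system $(M_m)$ of $\kk$-modules is \emph{null} if there is an integer $\delta$, called a \emph{bound}, such that all the maps $M_{m+\delta}\to M_m$ are zero. Null systems are closed under subobjects, quotients and extensions, and bounds add in an extension. We write $\approx$ for an isomorphism in the quotient abelian category. Finitely many values of $m$ may be ignored there. We use two standard facts.

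\smallskip
\noindent(A1) The constant systems form a full subcategory of the quotient category, closed under kernels. The functor $\varprojlim$ is defined on the quotient category, since $\varprojlim$ and $\varprojlim^1$ vanish on null systems.

\smallskip
\noindent(A2) Consider an inverse system of first quadrant spectral sequences $E^2_{s,t}\Rightarrow H_{s+t}$, with $E^2_{s,t}$ null for $t>0$. Then the edge map $H_d\to E^2_{d,0}$ has null kernel and cokernel. Their bounds depend only on $d$ and on the bounds of the $E^2_{s,t}$ with $s+t\leq d$. Indeed, the kernel and cokernel have finite filtrations by subquotients of these terms.

\section{Two classical computations of cohomology}\label{appB}

\begin{thm}[Lazard \cite{Laz}]\label{t-laz}
If $K$ is a uniform pro-$p$ group, its continuous cohomology $H^*(K;\Fp)$ is the exterior algebra on $H^1(K;\Fp)$.
\end{thm}

Under (H), this applies to the congruence subgroup of level $\fa_m$ in $G_n(R\otimes\Z_p)$. That group is the exponential of a powerful Lie lattice, so it is uniform, and its Frattini subgroup is the congruence subgroup of level $p\fa_m$ (see \cite{DDMS}).

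\begin{pr}\label{p-add}
Let $p\geq5$, let $s\geq2$, and let $V$ be a finite free $\kk$-module. Let $P^r$ be the part of $\mathrm{Sym}(V^\vee)^{\otimes r}$ that has total degree $s$ and positive degree in each factor. Give $P^*$ the cochain differential of the additive group $V$. Then
$$P^s=(V^\vee)^{\otimes s},\qquad H^s(P)=\Lambda^sV^\vee,\qquad H^{s-1}(P)=0.$$
\end{pr}

\begin{proof}
We have $P^{s+1}=0$. The coboundaries in $P^s$ are spanned by the tensors containing $x\otimes y+y\otimes x$ in two adjacent places. This gives $H^s(P)$.

Modulo $p$, the complex $P^*$ computes the part of polynomial degree $s$ in the rational cohomology of a vector group. By \cite[I.4.27]{Jan}, that cohomology is generated by classes of cohomological degree $1$ and polynomial degree $p^i$ ($i\geq0$), together with classes of cohomological degree $2$ and polynomial degree $p^i$ ($i\geq1$). For each generator, the difference between the two degrees is $0$ or at least $p-2\geq3$. So $H^{s-1}(P/pP)=0$. The complex $P$ has a finite filtration with quotients isomorphic to $P/pP$, whence $H^{s-1}(P)=0$.
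\end{proof}

\end{document}
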